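# Scattering for energy subcritical wave equations of either sign with a bounded critical Besov norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional wave equation with a focusing or defocusing power nonlinearity, for $3<p<5$ and without symmetry assumptions. We show that a solution is global and scatters if it stays bounded in the critical Besov space $\dot B^{s_p}_{2,q}\times\dot B^{s_p-1}_{2,q}$ for some $q<\infty$. The defocusing case with $q=2$ is a theorem of Dodson, Lawrie, Mendelson and Murphy. The statement is false for $q=\infty$.

## 1. Introduction

This paper concerns real solutions on $\mathbb R^{1+3}$ of
$$
\partial_t^2u-\Delta u+F(u)=0,\qquad F(u)=\iota|u|^{p-1}u,\qquad \vec u(0)=(u_0,u_1). \tag{1.1}
$$
Here $\vec u=(u,\partial_tu)$. The equation is defocusing for $\iota=1$ and focusing for $\iota=-1$. It is invariant under $u\mapsto\lambda^{-\frac2{p-1}}u(t/\lambda,x/\lambda)$, and it formally conserves
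$$
E(\vec u)=\int\tfrac12|\nabla_{t,x}u|^2+G(u)\,dx,\qquad G(u)=\tfrac{\iota}{p+1}|u|^{p+1}.
$$
Put $\dot{\mathcal H}^\sigma=\dot H^\sigma\times\dot H^{\sigma-1}$ and $\mathcal B^\sigma_q=\dot B^\sigma_{2,q}\times\dot B^{\sigma-1}_{2,q}$. These spaces are scale invariant when $\sigma=s_p:=\frac32-\frac2{p-1}$. They increase strictly with $q$, and $\mathcal B_2^\sigma=\dot{\mathcal H}^\sigma$. For $3<p<5$ we have $\frac12<s_p<1$, so critical data may have infinite energy.

Small data in $\dot{\mathcal H}^{s_p}$ scatter, by Lindblad and Sogge [LS]. Following Kenig and Merle [KM10], one expects the same of every solution whose critical norm stays bounded. For radial solutions and both signs, this was proved by Shen [Sh] for $3<p<5$ and by Dodson and Lawrie [DL] for $p=3$. Duyckaerts and Yang [DY] obtained a related radial criterion, and Dodson [D18] removed the hypothesis in the radial defocusing case. For $p>5$, see [KV, DKM14].

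Less is known without symmetry. Killip, Stovall and Visan [KSV] showed that the critical norm is unbounded for focusing solutions with $H^1\times L^2$ data that blow up in finite time. Dodson, Lawrie, Mendelson and Murphy [DLMM] proved that a bound in $\dot{\mathcal H}^{s_p}$ implies scattering for the defocusing equation with $3<p<5$. They left the focusing equation open, because their exclusion of solutions moving at the speed of light uses a defocusing Morawetz estimate.

We treat both signs, under a weaker hypothesis.

**Theorem 1.1 (Main Theorem).** *Let $3<p<5$, $\iota=\pm1$ and $2\le q<\infty$. Let $u$ solve (1.1), with data in $\mathcal B^{s_p}_q$ and maximal interval of existence $(T_-,T_+)$. Assume that*
$$
A:=\sup_{0\le t<T_+}\|\vec u(t)\|_{\mathcal B^{s_p}_q}<\infty. \tag{1.2}
$$
*Then $T_+=\infty$, and there is a free wave $v^+$ with $\vec u(t)-\vec v^{\,+}(t)\to0$ in $\mathcal B_q^{s_p}$ as $t\to\infty$. If also $\vec u(0)\in\dot{\mathcal H}^{s_p}$, then the convergence holds in $\dot{\mathcal H}^{s_p}$ and*
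$$
\sup_{t\ge0}\|\vec u(t)\|_{\dot{\mathcal H}^{s_p}}+\|u\|_{L^{2(p-1)}_{t,x}([0,\infty)\times\mathbb R^3)}\le C(p,q,A)\,\|\vec u(0)\|_{\dot{\mathcal H}^{s_p}}.
$$
*The same holds backward in time.*

**Remark 1.2.** The case $q=2$, $\iota=1$ contains the main theorem of [DLMM], and the case $q=2$, $\iota=-1$ settles the nonradial focusing problem. To our knowledge, the case $q>2$ is new for both signs. Duyckaerts and Yang [DY] ask whether weaker critical norms can be used in such criteria, as they can for the Navier–Stokes equations [GKP]. We do not remove (1.2) in the defocusing case, and we do not treat $p=3$.

**Remark 1.3.** The theorem fails for $q=\infty$. The data $(\epsilon|x|^{-2/(p-1)},0)$ generate a nonzero global self-similar solution which is bounded in $\mathcal B^{s_p}_\infty$. See [Pl], or use a contraction in the space $L^{a,\infty}_tL^b_x$ of Section 2. With $S(t)$ the free evolution, the $\mathcal B^{s_p}_\infty$ norm of $S(-\lambda t)\vec u(\lambda t)-S(-t)\vec u(t)$ does not depend on $t>0$. Scattering in that space would therefore force $F(u)=0$.

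### 1.1. Comments about the proof

We use the compactness and rigidity method of Kenig and Merle [KM08, KM10]. Time-Lorentz spaces allow us to run it in $\mathcal B^{s_p}_q$. Section 3 constructs critical elements and reduces them to three types: subluminal, self-similar, and traveling wave. The notion of subluminality comes from [KV], and these three scenarios appear in [DLMM]. Passing to a minimal invariant set, in the sense of Birkhoff, makes a separate concentrating scenario unnecessary.

In Sections 4 and 5 we show that the first two types have finite energy, and we exclude them by virial identities. The gain of regularity rests on the vanishing of the radiation [TVZ]. We express the double Duhamel argument of [T, DL, DLMM] through Friedlander's radiation field [F], in the spirit of the channels of energy in [DKM14]. We also use long-time Strichartz estimates, an idea of Dodson [D12] that was adapted to this equation in [DLMM].

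Section 6 treats a wave moving at the speed of light in the $x_1$ direction. The plan of gaining transverse regularity by angular separation is from [DLMM], where $1-\nu$ derivatives are obtained for every $\nu>0$. We obtain more than one derivative, which makes the potential energy finite. Put $\nabla'=(\partial_2,\partial_3)$. A virial identity in $x_1-t$ and a transverse virial identity then give, on average in time,
$$
\int\tfrac12|\nabla'u|^2+G(u)\,dx\le0,\qquad \int|\nabla'u|^2+(p-1)G(u)\,dx=0 .
$$
Since $p>3$, these force $\nabla'u=0$, whatever the sign of $G$.

## 2. Preliminaries

### 2.1. Notation and basic inequalities

Fix $p$, $q$, $\iota$, and write
$$
s=s_p,\qquad \delta=2-2s\in(0,1),\qquad \gamma=\tfrac{1+\delta}2,\qquad \mathcal B=\mathcal B^s_q,\qquad x=(x_1,x').
$$
Frequencies $M,N$ are dyadic. The operator $P_{\le M}$ has symbol $\varphi(\xi/M)$, where $\varphi$ is smooth, radially nonincreasing, equal to $1$ for $|\xi|\le1$, and equal to $0$ for $|\xi|\ge2$. We set $P_{>M}=1-P_{\le M}$ and $P_M=P_{\le M}-P_{\le M/2}$, and we write $u_M=P_Mu$, and so on.

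We use the norm
$$
\|(f,g)\|_{\mathcal B}^q=\int_0^\infty\Big(\int_{\mu\le|\xi|<2\mu}|\xi|^{2s}|\hat f|^2+|\xi|^{2s-2}|\hat g|^2\,d\xi\Big)^{q/2}\frac{d\mu}\mu .
$$
It is preserved by $S(t)$ and by the group $\mathcal G$ of spatial translations and scalings. If $g_n$ leaves every compact subset of $\mathcal G$, then $g_n\phi\rightharpoonup0$ for each $\phi\in\mathcal B$. Test functions are dense in $\mathcal B$, and multiplication by a test function is bounded on $\mathcal B$.

If $\phi_n$ is precompact in $\mathcal B$ and $\psi_n\rightharpoonup0$, then
$$
\|\phi_n+\psi_n\|_{\mathcal B}^q\ge\|\phi_n\|_{\mathcal B}^q+\|\psi_n\|_{\mathcal B}^q-o(1). \tag{2.1}
$$
To see this, reduce to a fixed $\phi$ with frequencies in an annulus. Then use asymptotic orthogonality for each $\mu$, and the inequality $(y+y')^{q/2}\ge y^{q/2}+y'^{q/2}$.

When $\|\vec u\|_{\mathcal B}\lesssim1$, Bernstein's inequality gives
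$$
\|u_{\le M}\|_\infty\lesssim M^{\frac2{p-1}},\quad \|u_{>M}\|_2\lesssim M^{-s},\quad \|\nabla_{t,x}u_{\le M}\|_2\lesssim M^{\frac\delta2},\quad \|u\|_{L^2(|x'|\le R)}\lesssim R^s. \tag{2.2}
$$
For the last bound, sum $\|u_N\|_{L^2(|x'|\le R)}\lesssim\min(1,RN)N^{-s}$ over $N$.

### 2.2. Strichartz estimates

Call $(a_1,b_1)$ *admissible* if $2<a_1<\infty$, $2<b_1\le\infty$ and $\frac1{a_1}+\frac1{b_1}<\frac12$. Its *order* is $\frac32-\frac1{a_1}-\frac3{b_1}$. Call $(a_2,b_2)$ a *source pair of order $\tau$* if $b_2>1$ and the conjugate pair is admissible of order $1-\tau$. Lorentz spaces are denoted by $L^{a,\nu}$.

**Lemma 2.1.** *Let $(\partial_t^2-\Delta)v=H+H'$ on an interval containing $t_0$. Let $(a_1,b_1)$ be admissible of order $\tau_1$, and let $(a_2,b_2)$ be a source pair of order $\tau$. If $\tau_1=\tau$, $b_1<\infty$ and $2\le\nu\le\infty$, then*
$$
\|\vec v\|_{L^\infty_t\mathcal B^\tau_\nu}+\|v\|_{L_t^{a_1,\nu}L_x^{b_1}}\lesssim\|\vec v(t_0)\|_{\mathcal B^\tau_\nu}+\|H\|_{L_t^{a_2,\nu}L_x^{b_2}}+\|H'\|_{L^1_t\dot B^{\tau-1}_{2,\nu}}. \tag{2.3}
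$$
*For any $\tau_1$ and $b_1$,*
$$
\begin{aligned}
\|\vec v_M\|_{L^\infty_t\dot{\mathcal H}^\tau}&+M^{\tau-\tau_1}\|(v_M,M^{-1}\partial_tv_M)\|_{L_t^{a_1}L_x^{b_1}}\\
&\lesssim\|\vec v_M(t_0)\|_{\dot{\mathcal H}^\tau}+\|H\|_{L_t^{a_2,\infty}L_x^{b_2}}+M^{\tau-1}\|P_MH'\|_{L^1_tL^2_x}.
\end{aligned} \tag{2.4}
$$

*Proof.* With Sobolev spaces in $x$ and Lebesgue norms in $t$, (2.3) is the classical Strichartz estimate [KT]. With Lebesgue norms in $t$, (2.4) is classical at $M=1$, for any admissible pair and any source pair. The conditions on the pairs are open. Keep $b_1,b_2$ fixed, vary the time exponents and the order, and apply real interpolation [BL]. Minkowski's inequality handles $H'$, and scaling gives (2.4) for all $M$. ∎

For a small fixed $\epsilon>0$ put
$$
\frac1a=\frac{1+s}{2p}+3\epsilon,\qquad \frac1b=\frac{2-s}{2p}-\epsilon.
$$
Then $\frac3{2p}<\frac1a+\frac1b<\frac12$, because $p>3$. Hence $(a,b)$ is admissible of order $s$, and $(a/p,b/p)$ is a source pair of order $s$. Define
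$$
X=L_t^{a,pq}L_x^b,\qquad X'=L_t^{a/p,\,q}L_x^{b/p},\qquad Y=L_t^{a/(p-1),\,\infty}L_x^{b/(p-1)}.
$$
Hölder's inequality gives
$$
\||u|^{p-1}v\|_{X'}\lesssim\|u\|_X^{p-1}\|v\|_X,\qquad \||u|^{p-1}\|_Y\lesssim\|u\|_X^{p-1}. \tag{2.5}
$$
Since $pq>a$, the quantity $\|u\|_{X(J)}^{pq}$ is superadditive in the time interval $J$. So if $\|u\|_{X(J)}\le L$, we can split $J$ into $C(L,\eta)$ intervals on each of which the norm is at most $\eta$.

**Lemma 2.2.** *There is $\sigma\in(0,\frac{1-\delta}4)$ with the following properties. For $0\le\tau\le2\sigma$ there is a source pair $(\frac a{p-1},b_\tau)$ of order $\tau$ such that*
$$
\|Vz\|_{L_t^{a/(p-1),\infty}L_x^{b_\tau}}\lesssim\|V\|_Y\|z\|_{L^\infty_t\dot H^\tau}. \tag{2.6}
$$
*Moreover, for every interval $J$,*
$$
\Big\|\int_JS(-t)(0,Vz)\,dt\Big\|_{\mathcal B^\sigma_\infty}\lesssim\|V\|_Y\|z\|_{L^\infty_t\dot B^\sigma_{2,\infty}}. \tag{2.7}
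$$

*Proof.* Put $\frac1{b_\tau}=\frac{p-1}b+\frac12-\frac\tau3$. We have $\frac12<\frac{p-1}a<1$, $\frac{p-1}b<\frac12$ and $(p-1)(\frac1a+\frac1b)>1$. So we obtain a source pair of order $\tau$ whenever $\tau\ge0$ is small. The inequalities of Hölder and Sobolev give (2.6).

To estimate frequency $M$ in (2.7), use (2.4) and (2.6). Take $\tau=2\sigma$ for $z_{\le M}$ and $\tau=0$ for $z_{>M}$. ∎

This $\sigma$ is fixed from now on.

### 2.3. Local theory and perturbations

A *solution* is a function $u$ that satisfies Duhamel's formula, is continuous with $\vec u(t)\in\mathcal B$, and lies in $X(J)$ for compact $J$. The usual contraction and subdivision arguments, based on (2.3) and (2.5), give the following.

**Proposition 2.3.**

1. *Each $\phi\in\mathcal B$ generates a unique maximal solution. If $\|u\|_{X([0,T_+))}<\infty$, then $T_+=\infty$ and $u$ scatters in $\mathcal B$. Data may also be prescribed at $t=\pm\infty$.*
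2. *If the free evolution of the data is small in $X(J)$, then the solution exists on $J$ and is small in $X(J)$. There is $\eta_0>0$ such that $\|\phi\|_{\mathcal B}\le\eta_0$ implies $\|u\|_{X(\mathbb R)}+\sup_t\|\vec u(t)\|_{\mathcal B}\lesssim\|\phi\|_{\mathcal B}$.*
3. *Let $v$ solve (1.1) on $J\ni t_0$ with an error $H$, and let $\|v\|_{X(J)}\le L$. Suppose $\epsilon=\|H\|_{X'(J)}+\|\vec u(t_0)-\vec v(t_0)\|_{\mathcal B}$ is small depending on $L$. Then $u$ exists on $J$, and $\|u-v\|_{X(J)}+\sup_J\|\vec u-\vec v\|_{\mathcal B}\le C(L)\epsilon$.*
4. *Two solutions whose data agree outside a closed ball agree outside the domain of influence of that ball.*
5. *If $\vec u(0)\in\dot{\mathcal H}^s$ and $\|u\|_{X(J)}\le L$, where $0\in J$, then*
$$
\sup_J\|\vec u\|_{\dot{\mathcal H}^s}+\|u\|_{L^{2(p-1)}_{t,x}}+\|F(u)\|_{L_t^{a/p,2}L_x^{b/p}}\le C(L)\|\vec u(0)\|_{\dot{\mathcal H}^s}.
$$

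For (5), regard (1.1) as a linear equation with potential $\iota|u|^{p-1}\in Y$. Solve it in $L_t^{a,2}L_x^b\subset X$, using (2.3) with $\nu=2$. By (5), for data in $\dot{\mathcal H}^s$ our solutions are the usual ones and have the usual lifespan.

## 3. Concentration compactness and reduction to three scenarios

Let $L(A)$ be the supremum of $\|u\|_{X(J)}$ over compact intervals $J$ and solutions with $\sup_J\|\vec u\|_{\mathcal B}\le A$. By Proposition 2.3, Theorem 1.1 follows once $L(A)<\infty$ for all $A$. We assume from now on that
$$
A_c:=\sup\{A:L(A)<\infty\}<\infty,
$$
and we seek a contradiction. The next lemma is the Palais–Smale property of [KM10], in Besov form. Its proof needs only one profile of the type introduced in [BG].

**Lemma 3.1.** *Let $u_n$ be solutions on compact intervals $J_n\ni0$, with $\limsup_n\sup_{J_n}\|\vec u_n\|_{\mathcal B}\le A_c$. Suppose the $X$ norms of $u_n$ on $J_n\cap[0,\infty)$ and on $J_n\cap(-\infty,0]$ both tend to infinity. Then $g_n\vec u_n(0)$ converges in $\mathcal B$ along a subsequence, for some $g_n\in\mathcal G$.*

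*Proof.* We pass to subsequences freely.

*Step 1: a profile.* Let $v$ be a free wave with $\|\vec v(0)\|_{\mathcal B}\lesssim1$, and put $\mu=\sup_MM^{-2/(p-1)}\|v_M\|_{L^\infty_{t,x}}$. Let $\frac1{a_\pm}=\frac1a\pm\epsilon'$ with $\epsilon'$ small. For small $\theta>0$, Hölder's inequality and (2.4) give
$$
\|v_M\|_{L_t^{a_\pm}L_x^b}\lesssim M^{\mp\epsilon'}\mu^\theta.
$$
Real interpolation gives $\|v\|_{L_t^{a,\infty}L_x^b}\lesssim\mu^\theta$. Interpolating with the $L_t^{a,q}L_x^b$ bound, we get $\|v\|_X\lesssim\mu^{\theta(1-1/p)}$.

The free evolution of $\vec u_n(0)$ is not small in $X$, so its $\mu$ is bounded below. After a scaling and a spacetime translation, the initial time becomes some $t_n\to t_\infty\in[-\infty,\infty]$, and
$$
S(-t_n)\vec u_n(t_n)=\phi+\psi_n,\qquad\phi\ne0,\qquad\psi_n\rightharpoonup0.
$$
Suppose $\psi_n\to0$. If $t_\infty$ is finite, we are done. If it is infinite, the free evolution is small in one time direction, which is impossible.

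It remains to exclude $\|\psi_n\|_{\mathcal B}\ge c>0$. Reversing time if necessary, assume $t_\infty<\infty$. Let $U$ be the solution with $S(-t)\vec U(t)\to\phi$ as $t\to t_\infty$. Let $v_n$ be the solution with $\vec v_n(t_n)=S(t_n)\psi_n$. By the small data theory, $\|\vec U(t)\|_{\mathcal B}$ and $\|\vec v_n(t)\|_{\mathcal B}$ are at least some $c'>0$ at all times.

*Step 2: decoupling.* Let $J_n'=[t_n,t_n']\subset J_n$ be intervals on which $U$ and $v_n$ are uniformly bounded in $X$. We claim that $\|u_n\|_{X(J_n')}$ is bounded and that
$$
\|\vec U(t)\|_{\mathcal B}^q+\|\vec v_n(t)\|_{\mathcal B}^q\le A_c^q+o(1)\quad\text{uniformly on }J_n'. \tag{3.1}
$$
We may assume that $J_n'$ converges to an interval $J'$, and that $U\in X$ on one interval containing all the $J_n'$. On that interval the set $\{S(-t)\vec U(t)\}$ is precompact.

Extend $v_n$ outside $J_n'$ as a free wave. The extensions are bounded in $X(\mathbb R)$, and the pairs are bounded in $L_t^\infty\mathcal B$. By local compactness they converge in $L^2_{\rm loc}$ and almost everywhere to some $v\in X$. This limit solves $(\partial_t^2-\Delta)v=-1_{J'}F(v)$ with zero data at $t=-\infty$. Hence $v=0$, by (2.3), (2.5) and subdivision. There are two consequences.

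First, $1_{J_n'}F(v_n)$ tends to zero weakly in $X'$, also after restriction to arbitrary time intervals. So $S(-t_n'')\vec v_n(t_n'')\rightharpoonup0$ for any $t_n''\in J_n'$.

Second,
$$
\|F(U+v_n)-F(U)-F(v_n)\|_{X'(J_n')}\lesssim\big\||U||v_n|^{p-1}+|U|^{p-1}|v_n|\big\|_{X'(J_n')}\to0.
$$
Indeed, we may approximate $U$ in $X$ by bounded functions of compact support. On compact sets, $v_n\to0$ in $L_t^{\bar a}L_x^{\bar b}$ for all $\bar a<a$ and $\bar b<b$.

Proposition 2.3(3) now shows that $u_n-U-v_n\to0$ in $X(J_n')$, and that the corresponding pairs tend to zero uniformly in $\mathcal B$. The claim follows from (2.1).

*Step 3.* Put $A'=(A_c^q-c'^q/2)^{1/q}$. Take $J_n'\subset J_n$ maximal subject to
$$
\|U\|_{X(J_n')}+\|v_n\|_{X(J_n')}\le2L(A')+1.
$$
By (3.1), for large $n$ both solutions have $\mathcal B$ norm at most $A'$ on $J_n'$. The sum of their $X$ norms is then at most $2L(A')$. Thus $J_n'=J_n\cap[t_n,\infty)$, and $u_n$ is bounded in $X$ there. This is a contradiction. ∎

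Let $\mathcal X_0$ consist of the data whose maximal solution satisfies $\sup_t\|\vec u(t)\|_{\mathcal B}\le A_c$ and has infinite $X$ norm in both time directions. By Lemma 3.1 and Proposition 2.3(3), this set is nonempty, closed, and sequentially compact modulo $\mathcal G$. Its elements have norm at least $\eta_0$.

For $\phi=(\phi_0,\phi_1)$ put $\Lambda(\phi)=|P_1\phi_0(0)|+|P_1\phi_1(0)|$. By compactness there is $c>0$ such that each $\mathcal G$-orbit in $\mathcal X_0$ meets
$$
\mathcal K_0=\{\phi\in\mathcal X_0:\Lambda(\phi)\ge c\}.
$$
No sequence in $\mathcal K_0$ tends weakly to zero. It follows that $\mathcal K_0$ is compact. It also follows that if $\phi$ ranges in a compact set and $g\phi\in\mathcal K_0$, then $g$ ranges in a compact subset of $\mathcal G$.

Call a set *invariant* if it is preserved by $\mathcal G$ and by the flow. By Zorn's lemma and the compactness of $\mathcal K_0$, there is a minimal nonempty closed invariant set $\mathcal X\subset\mathcal X_0$. Put $\mathcal K=\mathcal X\cap\mathcal K_0$. Minimality gives:

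**(M)** An invariant subset of $\mathcal X$ that is open or closed in $\mathcal X$ is either empty or all of $\mathcal X$.

A solution with data in $\mathcal X$ will be called a *critical element*. For each time $t$ in its lifespan $I$, choose $r(t)>0$ and $x(t)\in\mathbb R^3$ so that
$$
\Big(r(t)^{\frac2{p-1}}u\big(t,x(t)+r(t)\,\cdot\big),\ r(t)^{\frac2{p-1}+1}\partial_tu\big(t,x(t)+r(t)\,\cdot\big)\Big)\in\mathcal K.
$$
Implicit constants may depend on $\mathcal K$.

### 3.1. Properties of critical elements

For a closed ball $B$, let $d(\phi,B)$ be the distance in $\mathcal B$ from $\phi$ to the pairs supported in $B$.

**Lemma 3.2.** *Every critical element has the following properties.*

1. *There is $c_0>0$ such that $|t'-t|\le c_0r(t)$ implies $t'\in I$ and $r(t')\simeq r(t)$.*
2. *Given times $t_n$, translate and rescale $u$ by $t_n$, $x(t_n)$ and $r(t_n)$. A subsequence converges to a critical element $v$, locally uniformly on the lifespan of $v$. If $\tau_n\to\tau$ in that lifespan, then $r_v(\tau)\simeq r(t_n+\tau_nr(t_n))/r(t_n)$ for large $n$.*
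3. *$S(-t)\vec u(t)\rightharpoonup0$ in $\mathcal B$ as $t\to T_\pm$.*
4. *For every $\eta>0$ there is $R(\eta)$ such that, for all $t,t'\in I$,*
$$
d\big(\vec u(t'),B(x(t),R(\eta)r(t)+|t-t'|)\big)\le\eta. \tag{3.2}
$$
*Also,*
$$
|x(t)-x(t')|\le|t-t'|+C(r(t)+r(t')). \tag{3.3}
$$
5. *If $r\simeq1$, there is $M$ with $\inf_t\int_t^{t+1}\|\partial_2u_{\le M}\|_2^2\,dt'>0$.*

*Proof.* Parts (1) and (2) follow from the compactness of $\mathcal K$ and Proposition 2.3(3).

For (3), let $t_n\to T_+$. If $r(t_n)$ tends to $0$ or $\infty$, then each fixed frequency of $\vec u(t_n)$ tends to zero. If $r(t_n)\simeq1$, then $t_n\to\infty$ by (1), and the claim follows from compactness and dispersion. The same argument applies at $T_-$.

For $t'=t$, (3.2) follows from compactness and the density of test functions. For other $t'$, use parts (2) and (4) of Proposition 2.3. Now take $\eta\ll\eta_0$. If (3.3) failed for a large $C$, the ball in (3.2) would be disjoint from $B(x(t'),2R(\eta)r(t'))$. Splitting $\vec u(t')$ with a cutoff adapted to the latter ball would give $\|\vec u(t')\|_{\mathcal B}\lesssim\eta$, which is impossible.

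If (5) failed, then (2) would produce a critical element with $\partial_2v=0$ on a time interval. Such a solution is zero. ∎

**Definition 3.3.** A critical element is *subluminal* if there are $x_0\in\mathbb R^3$, times $t_-<t_0<t_+$ in $I$, and radii $0<R_\pm<|t_\pm-t_0|$ such that
$$
d(\vec u(t_\pm),B(x_0,R_\pm))<\eta_0.
$$

**Proposition 3.4.** *Up to the symmetries of (1.1), including rotations and time reversal, one of the following holds.*

- **(I)** *Every critical element is subluminal.*
- **(II)** *Some critical element is self-similar, in the sense that $I=(0,\infty)$ and $r(t)\simeq t$.*
- **(III)** *Some critical element is a traveling wave, in the sense that $I=\mathbb R$, $r(t)\simeq1$, and*
$$
|x_1(t)-t|\lesssim1,\qquad |x'(t)-x'(t')|\lesssim1+|t-t'|^{1/2}. \tag{3.4}
$$

*Proof.* Subluminality is an open, invariant condition. By (M), if (I) fails then no critical element is subluminal. Assume this, and put $R=R(\eta_0/2)$.

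*Step 1: the center moves at the speed of light.* Suppose that
$$
t_+-t_->|x(t_+)-x(t_-)|+R(r(t_+)+r(t_-)).
$$
Then Definition 3.3 holds with $x_0=x(t_-)$ and a suitable $t_0$. This is excluded, so (3.3) improves to
$$
\big|\,|x(t)-x(t')|-|t-t'|\,\big|\lesssim r(t)+r(t'). \tag{3.5}
$$

*Step 2: the scale has no deep minimum.* We claim that, for some $c\in(0,\frac12)$,
$$
r(t_2)\ge c\min(r(t_1),r(t_3))\qquad\text{whenever }t_1<t_2<t_3. \tag{3.6}
$$
Write $r_j=r(t_j)$ and suppose $r_2\le\epsilon\min(r_1,r_3)$, with $\epsilon$ small. By Lemma 3.2(1), $D:=t_3-t_2\ge c_0r_3$. Let $g\in\mathcal G$ be the scaling about $x(t_2)$ with ratio $(D-r_2)/(D+Rr_2)$. By (3.2),
$$
d\big(g\vec u(t_3),B(x(t_2),D-r_2)\big)\le\eta_0/2.
$$
The ratio is $1-O(r_2/D)$. By (3.3), $g$ moves $x(t_3)$ by $O(r_2)$. Thus $g$ is within $O(\epsilon)$ of the identity in the coordinates normalized at $t_3$. Compactness gives $\|g\vec u(t_3)-\vec u(t_3)\|_{\mathcal B}<\eta_0/2$. The same argument applies at $t_1$, so $u$ is subluminal. This contradiction proves (3.6).

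*Step 3: bounded scale.* Suppose some critical element has $r\simeq1$. It is global, and we take $x(0)=0$. Choose $T_n\to\infty$ with $x(T_n)/|x(T_n)|$ convergent, and rotate so that the limit is $e_1$. Then
$$
|x(T_n)|-|x(T_n)-x(t)|\to x_1(t).
$$
So (3.5) gives $x_1(t)=t+O(1)$. Squaring (3.5) gives the rest of (3.4). This is (III).

*Step 4: the remaining case.* Suppose no critical element has $r\simeq1$. Consider sequences of times with $t_{j+1}=t_j-c_0r(t_j)$. By Lemma 3.2(2), there is $n$ such that any $n+1$ consecutive values $r(t_j)$ include two with ratio larger than $c^{-3}$.

After a possible time reversal, there are therefore times $t'<t''$ with $r(t'')>c^{-3}r(t')$. By (3.6), $r\le r(t')/c$ before time $t'$. A second use of (3.6) gives
$$
r(\tau_1)\le r(\tau_2)/c\qquad\text{for }\tau_1<\tau_2\le t'.
$$
Start the sequence at $t_0=t'$. Each block of $n+1$ values must then contain a decrease by the factor $c^3$. It follows that $r(t_{j+n})\le c\,r(t_j)$.

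Hence $T_-$ is finite and $r(t)\simeq t-T_-$ for $t\le t'$. Applying Lemma 3.2(2) along the times $t_j$ gives (II). ∎

## 4. The subluminal critical element

The two results of this section together exclude (I). The second will also be used for (II).

**Proposition 4.1 (Additional regularity).** *In case (I), $\mathcal K$ is bounded in $\mathcal B^{1+\sigma}_\infty$.*

**Proposition 4.2 (Rigidity).** *The set $\mathcal K$ cannot be bounded in $\mathcal B_\infty^{1+\sigma}$.*

### 4.1. An estimate for the radiation field

For $\phi=(f,g)$ and $(\rho,\omega)\in\mathbb R\times\mathbb S^2$, define
$$
\mathcal F\phi(\rho,\omega)=\rho\big(\hat g(\rho\omega)-i\rho\hat f(\rho\omega)\big),\qquad \mathcal R\phi(\tau,\omega)=\int e^{-i\rho\tau}\mathcal F\phi(\rho,\omega)\,d\rho.
$$
Up to a constant, $\int_{\mathbb S^2}\int_{\mu\le|\rho|<2\mu}|\mathcal F\phi|^2$ is the squared $\dot{\mathcal H}^1$ norm of the part of $\phi$ with $\mu\le|\xi|<2\mu$. This holds because the cross term is odd under $(\rho,\omega)\mapsto(-\rho,-\omega)$. For integrable $H$ of compact support,
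$$
\mathcal F\int S(-t)(0,H(t))\,dt=\rho\iint e^{i\rho(t-x\cdot\omega)}H(t,x)\,dx\,dt. \tag{4.1}
$$

Given a critical element and $0<|h|\le1$, set
$$
z=\frac{u(t,x+h)-u(t,x)}{|h|}.
$$
Then
$$
(\partial_t^2-\Delta)z+Vz=0,\qquad |V|\lesssim|u(t,x)|^{p-1}+|u(t,x+h)|^{p-1}. \tag{4.2}
$$
For fixed $h$, $\vec z$ is bounded in $\dot{\mathcal H}^0\cap\mathcal B^\sigma_\infty$. Uniformly in $h$,
$$
\|\vec z_M\|_{\dot{\mathcal H}^0}\lesssim M^{1-s}. \tag{4.3}
$$

**Lemma 4.3.** *Assume $0\in I$. Let $\mathcal C_\pm\subset\{\pm t\ge0\}$ be closed sets that are compact in bounded time slabs. Let $\Omega\subset\mathbb S^2$ be measurable, $\tau_0$ a continuous function, and $c>0$. Suppose that*
$$
\pm\big(t-x\cdot\omega-\tau_0(\omega)\big)\ge c\qquad\text{for }(t,x)\in\mathcal C_\pm,\ \omega\in\Omega.
$$
*Suppose that on $\mathcal O=(I\times\mathbb R^3)\setminus(\mathcal C_+\cup\mathcal C_-)$ we have $|V|\le V_1+V_2$ and $z=\tilde z$, where $V_1,V_2\ge0$. Then, for $M\ge1$,*
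$$
M^{\sigma-1}\|\mathcal F\vec z(0)\|_{L^2(\{M\le|\rho|\le2M\}\times\Omega)}\lesssim_cM^{\sigma-1}\|V_1\tilde z\|_{L^1_tL^2_x}+\|V_2\|_Y\|\tilde z\|_{L^\infty_t\dot B^\sigma_{2,\infty}}.
$$

*Proof.* Take a smooth $\chi_+$ that equals $1$ on $(-\infty,-c/2]$ and $0$ on $[c/2,\infty)$. Put $\chi_-=1-\chi_+$. Define $\Pi_\pm\phi$ as follows: multiply $\mathcal R\phi$ by $\chi_\pm(\tau-\tau_0(\omega))$, transform back to the variable $\rho$, and restrict to $\{M\le|\rho|\le2M\}\times\Omega$.

The cutoffs are bounded on $L^2(\mathbb R)$ and on $H^{-1}(\mathbb R)$. Hence $\|\Pi_\pm\phi\|_2$ is controlled by $\|\phi\|_{\dot{\mathcal H}^1}$ and also by $M\|\phi\|_{\dot{\mathcal H}^0}$. Splitting $\phi$ at frequency $M$, we see that $\Pi_\pm$ is bounded on $\mathcal B$ and that
$$
\|\Pi_\pm\phi\|_2\lesssim M^{1-\sigma}\|\phi\|_{\mathcal B^\sigma_\infty}.
$$

Apply $\Pi_+$ to Duhamel's formula
$$
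\vec z(0)=S(-T)\vec z(T)+\int_0^TS(-t)(0,Vz)\,dt.
$$
By (4.1), the part of the source in $\mathcal C_+$ has radiation field supported in $\tau\ge\tau_0(\omega)+c$, for $\omega\in\Omega$. So $\Pi_+$ annihilates it.

Split the remaining source according to $|V|\le V_1+V_2$. Bound the first part by the energy inequality and the second by (2.7). As $T\to T_+$, the free term tends weakly to zero by Lemma 3.2(3). This bounds $\Pi_+\vec z(0)$. Negative times bound $\Pi_-\vec z(0)$ in the same way. ∎

### 4.2. Additional regularity

*Proof of Proposition 4.1.* By compactness, it suffices to prove a uniform bound near each $\phi\in\mathcal K$. Let $u$ have data $\phi$, and take $x_0,t_0,t_\pm,R_\pm$ from Definition 3.3. Put
$$
2c=\min_\pm(|t_\pm-t_0|-R_\pm),\qquad t_+^*=\max(t_+,0),\qquad t_-^*=\min(t_-,0),
$$
$$
\mathcal C_\pm=\{\pm t\ge\pm t_\pm^*,\ |x-x_0|\le|t-t_0|-c\}.
$$
The geometric hypothesis of Lemma 4.3 holds with $\Omega=\mathbb S^2$ and $\tau_0(\omega)=t_0-x_0\cdot\omega$.

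Let $v_\pm$ be small global solutions whose data at $t_\pm$ agree with those of $u$ outside $B(x_0,R_\pm)$. Define $U\in X(\mathbb R)$ to be $u$ on $[t_-^*,t_+^*]$, and to be $v_\pm$ beyond these times. For $|h|<c$, finite speed of propagation gives
$$
|V|\lesssim|U|^{p-1}+|U(t,x+h)|^{p-1}\qquad\text{on }\mathcal O.
$$
For data near $\phi$, we use the same sets and add the change in $\vec u(t_\pm)$ to the data of $v_\pm$. Then $U$ varies continuously in $X$.

Let $z^\flat$ solve $(\partial_t^2-\Delta)z^\flat=-1_{\mathcal C_+\cup\mathcal C_-}Vz$ with zero data at time $0$. It is supported in $\mathcal C_+\cup\mathcal C_-$. So $\tilde z=z-z^\flat$ equals $z$ on $\mathcal O$ and solves
$$
(\partial_t^2-\Delta)\tilde z+1_{\mathcal O}V\tilde z=0.
$$
Put $Z=\|\vec z(0)\|_{\mathcal B^\sigma_\infty}<\infty$. By (2.7) and subdivision,
$$
\|\tilde z\|_{L_t^\infty\dot B^\sigma_{2,\infty}}\le C_1Z,
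$$
where $C_1$ is uniform in $h$ and for data near $\phi$.

Given $\eta>0$, approximate $U$ in $X$ by a bounded function of compact support, and shrink the neighborhood of $\phi$. We obtain $|V|\le V_1+V_2$ on $\mathcal O$. Here $\|V_2\|_Y\le\eta$, and $V_1$ is a fixed bounded function of compact support.

Since $\dot B^\sigma_{2,\infty}\subset L^2_{\rm loc}$, we can use Lemma 4.3 above a frequency $M_0$, and (4.3) below it. This gives
$$
Z\le C(M_0)+CC_1\big(C_\eta M_0^{\sigma-1}+\eta\big)Z.
$$
Choose $\eta$ small and then $M_0$ large. We get a bound for $Z$ that is independent of $h$. Let $h\to0$ along each coordinate axis. ∎

### 4.3. Rigidity in the energy space

Suppose $(\partial_t^2-\Delta)w+F(w)=f$. Put
$$
e=\tfrac12|\nabla_{t,x}w|^2+G(w),\qquad m=-w_t\nabla w,\qquad \mathcal L=\tfrac12(w_t^2-|\nabla w|^2)-G(w).
$$
Then
$$
\partial_te+\operatorname{div}m=fw_t, \tag{4.4}
$$
$$
\partial_tm_j+\operatorname{div}(\partial_jw\,\nabla w)+\partial_j\mathcal L=-f\,\partial_jw, \tag{4.5}
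$$
$$
\partial_t(ww_t)=\tfrac12\Delta w^2+2\mathcal L-(p-1)G(w)+fw. \tag{4.6}
$$

*Proof of Proposition 4.2.* Suppose that $\mathcal K$ is bounded in $\mathcal B^{1+\sigma}_\infty$. By interpolation, it is compact in $\dot{\mathcal H}^\tau$ for $s<\tau\le1$. In particular its first components form a compact subset of $L^{p+1}$.

The pair $(p,2p)$ is admissible of order $s_0=\frac32-\frac5{2p}\in(s,1)$. Apply (2.4) to $u$, and apply (2.4) and (2.6) to $z$. On compact time intervals this gives
$$
\|u_M\|_{L^p_tL^{2p}_x}\lesssim\min(M^{s_0-s},M^{s_0-1}).
$$
Thus $F(u)\in L^1_{t,\rm loc}L^2_x$. Mollification justifies (4.4)–(4.6) for $w=u$ and $f=0$. The energy $E$ and the momentum $\mathbf P=\int m\,dx$ are conserved.

By (M), $E$ vanishes either everywhere or nowhere on $\mathcal X$. Let $\chi$ be a test function equal to $1$ on the unit ball, and put $\chi_T=\chi(\cdot/4T)$. Scaling and (2.2) give
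$$
\Big|\int\chi_Tuu_t\,dx\Big|\lesssim\|\chi_Tu\|_{\dot B^{1-s}_{2,1}}\lesssim T^{1-\delta}. \tag{4.7}
$$

*Case 1: $E=0$ on $\mathcal X$.* We use Levine's concavity argument [Le], followed by a truncated virial argument of the kind used in [KSV]. Both rest on the identity
$$
2\mathcal L-(p-1)G=\tfrac{p+3}2u_t^2+\tfrac{p-1}2|\nabla u|^2-(p+1)e. \tag{4.8}
$$

Suppose $T_+<\infty$. Then $r(t)\to0$, and $x(t)$ converges by (3.3). By (3.2), $u(t)$ is supported in a ball of radius $2(T_+-t)$. Hence $y(t)=\|u(t)\|_2^2\to0$. Also $y>0$, since $u(t)=0$ and $E=0$ would imply $\vec u(t)=0$. By (4.6) and (4.8),
$$
yy''\ge(p+3)\,y\,\|u_t\|_2^2\ge\tfrac{p+3}4(y')^2.
$$
So $y^{-(p-1)/4}$ is concave and tends to $+\infty$ at a finite time, which is impossible. The same applies at $T_-$. Thus all critical elements are global.

It follows that $\sup_{[0,T]}r=o(T)$. Otherwise there are $t_n\le T_n\to\infty$ with $r(t_n)\gtrsim T_n$. After rescaling at $t_n$, the original time $0$ stays at bounded distance, while its scale tends to zero. This contradicts Lemma 3.2(2), because the limit solution is global.

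Take $x(0)=0$. For large $T$, (3.3) gives $|x(t)|\le2T$ on $[0,T]$. Compactness, (4.6) and (4.8) then give
$$
\frac d{dt}\int\chi_Tuu_t\,dx\ge(c-o(1))\,r(t)^{-\delta}\qquad\text{on }[0,T].
$$
The error terms involve only the region $|x-x(t)|\ge2T\gg r(t)$, and the one containing $\Delta\chi_T$ is controlled by the $L^6$ norm there. Since $T^{\delta-1}\int_0^Tr^{-\delta}\,dt\to\infty$, this contradicts (4.7).

*Case 2: $E\ne0$ on $\mathcal X$.* Then $|E|\simeq1$ on $\mathcal K$, so $|E(\vec u)|\simeq r(t)^{-\delta}$. After scaling, $r\simeq1$ and $u$ is global. We use virial identities with a drift, as in [DKM16].

Take $x(0)=0$. Choose $T_n\to\infty$ so that $x(T_n)/T_n$ converges. After a rotation the limit is $\ell e_1$, and $|\ell|\le1$ by (3.3). Write $\langle\cdot\rangle$ for the limit of $T_n^{-1}\int_0^{T_n}\int_{\mathbb R^3}$, along a further subsequence, and put $k=-\langle\mathcal L\rangle$.

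Test (4.4) and (4.5) against $x_j\chi_{T_n}$, and test (4.6) against $\chi_{T_n}$. Compactness and (4.7) give
$$
\mathbf P=\ell Ee_1,\qquad\langle(\partial_1u)^2\rangle=\ell^2E+k,\qquad\langle(\partial_2u)^2\rangle=\langle(\partial_3u)^2\rangle=k,\qquad\langle G\rangle=-\tfrac{2k}{p-1}.
$$
Since $e=u_t^2-\mathcal L$, we also have $\langle u_t^2\rangle=E-k$. Inserting these into the definition of $\mathcal L$ yields
$$
(1-\ell^2)E=\tfrac{2(p-3)}{p-1}\,k.
$$
Lemma 3.2(5) gives $k>0$, so $|\ell|<1$. But then
$$
0\le\langle(u_t+\ell\,\partial_1u)^2\rangle=(1-\ell^2)\big((1-\ell^2)E-k\big)=(1-\ell^2)\,\tfrac{p-5}{p-1}\,k<0.
$$
This contradiction completes the proof. ∎

## 5. The self-similar critical element

**Proposition 5.1.** *Case (II) does not occur.*

### 5.1. A long-time Strichartz estimate

For a critical element and an interval $J\subset I$, define
$$
\lambda_M(J)=M^{-\frac1{p-1}}\|u_{\le M}\|_{L_t^{p-1}L_x^\infty(J)}.
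$$
By (2.2), $\lambda_M(J)^{p-1}\lesssim M|J|$. Decompose
$$
F(u)=F(u_{\le M})+H_1+H_2,\qquad |H_1|\lesssim|u_{\le M}|^{p-1}|u_{>M}|,\qquad |H_2|\lesssim|u_{>M}|^p.
$$
By (2.2) and (2.5),
$$
M^{-1}\|\nabla F(u_{\le M})\|_{L_t^1L_x^2}+\|H_1\|_{L^1_tL^2_x}\lesssim M^{1-s}\lambda_M^{p-1},\qquad\|H_2\|_{X'}\lesssim\|u_{>M}\|_X^p. \tag{5.1}
$$

**Lemma 5.2.** *Let $J$ be compact and $t_1\in J$. If $\epsilon=\|P_{>M}\vec u(t_1)\|_{\mathcal B}+\lambda_M(J)^{p-1}$ is small enough, then*
$$
\|u_{>M}\|_{X(J)}+\sup_J\|P_{>M}\vec u\|_{\mathcal B}+M^{-\frac1{p-1}}\|u_{2M}\|_{L_t^{p-1}L_x^\infty(J)}\lesssim\epsilon.
$$

*Proof.* The pair $(p-1,\infty)$ is admissible of order $s+\frac1{p-1}$. By (2.3), (2.4) and (5.1), the left side is at most $C(\epsilon+\|u_{>M}\|_{X(J)}^p)$. Conclude by continuity in the interval. ∎

**Corollary 5.3.** *Let $0<\beta<1$, and let $\eta$ be small depending on $\beta$. If $\sup_J\|P_{>M}\vec u\|_{\mathcal B}\le\eta$, then*
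$$
\lambda_{2M}(J)\le2^{-\frac\beta{p-1}}\lambda_M(J)+C\eta^{1/2}. \tag{5.2}
$$
*Consequently, if $\sup_J\|P_{>M_0}\vec u\|_{\mathcal B}\le\eta$ and $M\ge M_0$, then*
$$
\lambda_M(J)\le(M_0/M)^{\frac\beta{p-1}}\lambda_{M_0}(J)+C_\beta\,\eta^{1/2}. \tag{5.3}
$$

*Proof.* Split $J$ into at most $1+\lambda_M(J)^{p-1}/\eta$ intervals on which $\lambda_M^{p-1}\le\eta$. Apply Lemma 5.2 on each and sum the $(p-1)$th powers. This gives
$$
\lambda_{2M}\le2^{-\frac1{p-1}}\lambda_M+C\eta+C\eta^{1-\frac1{p-1}}\lambda_M,
$$
which implies (5.2). Iterating (5.2) gives (5.3). ∎

### 5.2. Additional regularity

*Proof of Proposition 5.1.* Let $u$ be as in (II). Take $\beta=\gamma$, and let $\eta$ be small. By compactness there is a dyadic $M_0$ such that $\|P_{>M}\vec u(t)\|_{\mathcal B}\le\eta$ whenever $Mt\ge M_0$.

Fix $T>1$ and put $\mu_M=\lambda_M([M_0/M,T])$, which vanishes for small $M$. The interval $[M_0/2M,M_0/M]$ contributes $O(M_0^{1/(p-1)})$ to $\mu_{2M}$. So (5.2) gives
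$$
\mu_{2M}\le2^{-\frac\gamma{p-1}}\mu_M+C(M_0).
$$
Hence $\lambda_{M_0}([1,T])\le C(M_0)$, uniformly in $T$. Since $\eta$ is arbitrary, (5.3) shows that
$$
\lambda_M:=\lambda_M([1,\infty))\to0\qquad\text{as }M\to\infty.
$$

For large $M$, apply Lemma 5.2 on $[1,T]$ with $t_1=T$. As $T\to\infty$ we have $\|P_{>M}\vec u(T)\|_{\mathcal B}\to0$. Therefore
$$
\|P_{>M}\vec u(1)\|_{\mathcal B}\lesssim\lambda_M^{p-1},\qquad\lambda_{2M}\le2^{-\frac1{p-1}}\lambda_M+C\lambda_M^{p-1}.
$$
The second inequality gives $\lambda_M^{p-1}\lesssim M^{-\gamma}$. Since $s+\gamma=\frac32>1+\sigma$, the first then bounds $\vec u(1)$ in $\mathcal B^{1+\sigma}_\infty$.

The constants depend only on $\mathcal K$ and on the constants in $r(t)\simeq t$. They are therefore the same for all rescalings of $u$ about $t=0$. Thus the normalized trajectory of $u$ is bounded in $\mathcal B^{1+\sigma}_\infty$.

By minimality, the $\mathcal G$-orbit of this trajectory is dense in $\mathcal X$. So every element of $\mathcal K$ is a limit of points $g_n\phi_n$, with $\phi_n$ on the normalized trajectory and $g_n$ in a fixed compact set. Hence $\mathcal K$ is bounded in $\mathcal B^{1+\sigma}_\infty$, contrary to Proposition 4.2. ∎

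## 6. The traveling wave critical element

**Proposition 6.1.** *Case (III) does not occur.*

Throughout this section $u$ is as in (III). The proof has three ingredients: a long-time estimate, transverse regularity, and two virial identities.

The long-time estimate states that, for every $\beta<1$,
$$
\sup_{|J|\le M^\beta}\big(\lambda_M(J)+\|u_{>M}\|_{X(J)}\big)\to0\qquad\text{as }M\to\infty. \tag{6.1}
$$
Indeed, $\sup_t\|P_{>M}\vec u(t)\|_{\mathcal B}\to0$ by compactness. Apply (5.3) with an exponent in $(\beta,1)$, and use $\lambda_{M_0}^{p-1}\lesssim M_0|J|$. This handles the first term. Lemma 5.2 then handles the second.

### 6.1. Additional transverse regularity

**Proposition 6.2.** *We have $\sup_t\|\nabla'\vec u(t)\|_{\mathcal B^\sigma_\infty}<\infty$.*

*Proof.* Take $h\perp e_1$ in (4.2), and put $Z=\sup_t\|\vec z(t)\|_{\mathcal B^\sigma_\infty}<\infty$. By (4.3), $\|z\|_{L^\infty_tL^2_x}\lesssim1+Z$. The hypotheses are invariant under translations, so it suffices to estimate $\vec z(0)$ with $x(0)=0$.

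Fix a small $\eta$. Let $M$ be large, and put $T=M^\gamma$. Choose a dyadic $N\simeq M^\kappa$, where $\kappa=\frac{1+\gamma}2$. With $R=R(\eta)\sup r$, define
$$
\mathcal C_\pm=\{\pm t\ge T,\ |x-x(\pm T)|\le|t|-T+R+1\}.
$$
By (3.4), on $\mathcal C_\pm$ we have
$$
\pm(t-x\cdot\omega)\ge\tfrac12T|\omega-e_1|^2-CT^{1/2}|\omega-e_1|-C-R.
$$
For $K=K(\eta)$ large, the right side is at least $1$ on
$$
\Omega=\{|\omega-e_1|\ge KT^{-1/2}\}.
$$
So Lemma 4.3 applies with $\tau_0=0$ and $c=1$.

For $|t|\le T$, write $u=u_{\le N}+u_{>N}$ and use (6.1) at frequency $N$. This is allowed because $\gamma<\kappa$. For $|t|\ge T$ and $(t,x)\in\mathcal O$, the solution $u$ agrees at both $(t,x)$ and $(t,x+h)$ with a solution of $X$ norm $O(\eta)$. Thus $|V|\le V_1+V_2$ on $\mathcal O$, where, for large $M$,
$$
\|V_1\|_{L^1_tL^\infty_x}\lesssim N,\qquad\|V_2\|_Y\lesssim\eta.
$$

For $\omega\notin\Omega$, we use $h\perp e_1$ directly:
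$$
|\mathcal F\vec z(0)|\le KT^{-1/2}|\rho|\,|\mathcal F\vec u(0)|.
$$
Combining the two sets of directions gives
$$
M^{\sigma-1}\|\mathcal F\vec z(0)\|_{L^2(M\le|\rho|\le2M)}\lesssim KM^{\sigma-\frac{\gamma-\delta}2}+M^{\sigma-(1-\kappa)}(1+Z)+\eta Z.
$$
Both powers of $M$ are negative, since $\frac{\gamma-\delta}2=1-\kappa=\frac{1-\delta}4>\sigma$.

Choose $\eta$ small and then $M$ large, and use (4.3) for the remaining frequencies. We obtain $Z\le C+\frac12Z$, with $C$ independent of $h$. Let $h\to0$. ∎

It follows that $\|\nabla'u_N\|_2\lesssim\min(N^{\delta/2},N^{-\sigma})$. The Gagliardo–Nirenberg inequality in $x'$ and Bernstein's inequality give
$$
\|u_N\|_{p+1}^{p+1}\lesssim\sup_{x_1}\|u_N\|_{L^{p-1}_{x'}}^{p-1}\,\|\nabla'u_N\|_2^2\lesssim\|\nabla'u_N\|_2^2.
$$
So the series $\sum_N(\|\nabla'u_N\|_2+\|u_N\|_{p+1})$ converges uniformly in $t$. For each $N$, the family $u_N(t,x(t)+\cdot)$ is precompact in $H^2$. Consequently $w=u_{\le M}$ satisfies, uniformly in $t$ and $M$,
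$$
\|\nabla'w\|_2+\|w\|_{p+1}\lesssim1,\qquad\lim_{R\to\infty}\int_{|x-x(t)|\ge R}|\nabla'w|^2+|w|^{p+1}\,dx=0. \tag{6.2}
$$

### 6.2. The truncation error

Take $x(0)=0$, let $M$ be large, and put $T=M^\gamma$ and $w=u_{\le M}$. Let $R=C_0T^{1/2}$, with $C_0$ so large that $|x'(t)|\le R/2$ on $[0,T]$. The function $w$ solves $(\partial_t^2-\Delta)w+F(w)=f$, where
$$
f=P_{>M}F(w)-P_{\le M}H_1-P_{\le M}H_2.
$$

**Lemma 6.3.** *On $[0,T]\times\mathbb R^3$,*
$$
\iint|fw_t|\lesssim M^\delta,\qquad\iint|f|\big(R|\nabla'w|+1_{|x'|\le2R}|w|\big)\lesssim RM^{\delta/2}.
$$

*Proof.* By (5.1) and (6.1), the first two terms of $f$ are $O(M^{\delta/2})$ in $L^1_tL^2_x$. Their contributions are acceptable by (2.2) and (6.2).

The last term of $f$ is bounded in $X'$. Let $(a_1,b_1)$ be conjugate to $(a/p,b/p)$, and put $W=L_t^{a_1,1}L_x^{b_1}$. This pair is admissible of order $\delta/2$, so $1/a_1<\delta/4$. By Hölder's inequality, it suffices to prove
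$$
\|w_t\|_W\lesssim M^\delta,\qquad\|\nabla'w\|_W+R^{-1}\|1_{|x'|\le2R}\,w\|_W\lesssim M^{\delta/2}. \tag{6.3}
$$

Let $1\le N\le M$. On an interval of length $N^\gamma$ we have $\lambda_N+\|u_{>N}\|_X\lesssim1$, by (6.1). Let $(\tilde a,b_1)$ be admissible of order $\tilde\tau$. On such an interval,
$$
\|\nabla'u_N\|_{L_t^{\tilde a}L_x^{b_1}}+N^s\|(u_N,N^{-1}\partial_tu_N)\|_{L_t^{\tilde a}L_x^{b_1}}\lesssim N^{\tilde\tau}.
$$
The bound for the second term follows from (2.4) and (5.1). For the first term, apply (2.4) with $\tau=0$ to the transverse difference quotients $\vec z$, which are uniformly bounded in $\dot{\mathcal H}^0$. Their potential splits as $V_1+V_2$, with $\|V_1\|_{L^1_tL^\infty_x}\lesssim N$ and $\|V_2\|_Y\lesssim1$. The $V_2$ part is handled by (2.6).

Sum over $O((M/N)^\gamma)$ such intervals, and interpolate between two values of $\tilde a$ on either side of $a_1$. This gives
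$$
\|\nabla'u_N\|_W+N^s\|(u_N,N^{-1}\partial_tu_N)\|_W\lesssim(M/N)^{1/a_1}N^{\delta/2}.
$$
Summing over $1\le N\le M$ proves (6.3) for these frequencies.

For the frequencies below $1$, (2.2) gives
$$
\|\nabla_{t,x}u_{\le1/2}\|_{b_1}\lesssim1,\qquad\|u_{\le1/2}\|_{L^{b_1}(|x'|\le2R)}\lesssim R^s.
$$
The time norm costs a factor $T^{1/a_1}\le M^{\delta/2}$. This proves (6.3). ∎

### 6.3. Two virial identities

*Proof of Proposition 6.1.* Since $\gamma>\delta$, both $M^\delta$ and $RM^{\delta/2}$ are $o(T)$. Define
$$
D=\frac1T\int_0^T\!\!\int|\nabla'w|^2\,dx\,dt,\qquad\Gamma=\frac1T\int_0^T\!\!\int G(w)\,dx\,dt.
$$
By Lemma 3.2(5), $D\ge c>0$ for all large $M$.

Fix $\epsilon>0$. By (6.2), there is $R_1$ such that the integral in (6.2) over $|x-x(t)|\ge R_1$ is at most $\epsilon$. By (3.4), we can choose a bounded smooth function $\alpha$, independent of $M$, with $0\le\alpha'\le1$ and $\alpha'(x_1-t)=1$ on $B(x(t),R_1)$. From (4.4),
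$$
\frac d{dt}\int\alpha(x_1-t)\,e\,dx=-\int\alpha'\Big[\tfrac12(w_t+\partial_1w)^2+\tfrac12|\nabla'w|^2+G(w)\Big]dx+\int\alpha fw_t\,dx.
$$
Integrate over $[0,T]$. The boundary terms and the forcing term are $O_\epsilon(M^\delta)$, by (2.2), (6.2) and Lemma 6.3. Discarding the first square gives
$$
\tfrac12D+\Gamma\le C\epsilon+o(1). \tag{6.4}
$$

Next let $\zeta(x')=x'\psi(x'/R)$, where $\psi$ is smooth, equals $1$ on the unit disc, and is supported in the disc of radius $2$. Put $\theta=\operatorname{div}'\zeta$. Summing over $j,k\in\{2,3\}$, we obtain from (4.5) and (4.6)
$$
\begin{aligned}
\frac d{dt}\int\Big(\zeta_jm_j-\tfrac12\theta ww_t\Big)dx={}&\int\partial_k\zeta_j\,\partial_jw\,\partial_kw+\tfrac{p-1}2\,\theta\,G(w)-\tfrac14(\Delta\theta)w^2\,dx\\
&-\int f\big(\zeta\cdot\nabla'w+\tfrac12\theta w\big)\,dx.
\end{aligned}
$$
After integration over $[0,T]$, the boundary terms and the forcing term are $O(RM^{\delta/2})$. By (2.2), the integral containing $\Delta\theta$ is $O(R^{2s-2})$ at each time.

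On $|x'|\le R$ we have $\partial_k\zeta_j=\delta_{jk}$ and $\theta=2$. Elsewhere these weights are bounded and $|x-x(t)|\ge R/2$, so (6.2) applies. Therefore
$$
D+(p-1)\Gamma=o(1). \tag{6.5}
$$

Multiply (6.4) by $p-1$ and subtract (6.5). The potential energy cancels, leaving
$$
\tfrac{p-3}2\,D\le C\epsilon+o(1).
$$
Choose $\epsilon$ small and let $M\to\infty$. This contradicts $D\ge c$. ∎

*Proof of Theorem 1.1.* If $A_c<\infty$, one of the three cases of Proposition 3.4 holds. Case (I) is excluded by Propositions 4.1 and 4.2, case (II) by Proposition 5.1, and case (III) by Proposition 6.1. Hence $L(A)<\infty$ for every $A$.

Under (1.2) we therefore have $\|u\|_{X([0,T_+))}\le L(A)$. Proposition 2.3(1) gives global existence and scattering in $\mathcal B$. For data in $\dot{\mathcal H}^s$, Proposition 2.3(5) gives the stated bounds, and (2.3) with $\nu=2$ gives scattering in $\dot{\mathcal H}^s$. ∎
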